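\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Claim}[Th]{Claim}
\theoremstyle{definition}
\newtheorem{Rem}[Th]{Remark}
\numberwithin{equation}{section}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\wid}{\operatorname{wid}}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\f}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[The automorphic width]{On the automorphic width of an acylindrically hyperbolic group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

For a subset $\Omega$ of a group $G$, put
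$$
\Omega^*=\{\f(g)^{\pm1} : g\in\Omega,\ \f\in\Aut(G)\}.
$$
If $h$ lies in the subgroup $H$ generated by $\Omega^*$, let $l_\Omega(h)$ be the least number of factors from $\Omega^*$ needed to write $h$. The supremum of $l_\Omega$ on $H$ is the {\it width} $\wid(H,\Omega^*)$. When $\Omega$ is a finite generating set of $G$, we speak of the {\it automorphic length} and the {\it automorphic width}; the former is also known as the Aut-invariant word norm. Another choice of $\Omega$ changes the length by a bounded factor, so the finiteness of the automorphic width is a property of $G$ alone.

For a free group this is the width relative to the primitive elements. Bardakov, Shpilrain and Tolstykh \cite{BST} proved that it is infinite for non-abelian free groups of finite rank, and noted that it falls to two in infinite rank. We build on two ideas from their paper. The first, which they apply to palindromes, is that a width is infinite once there is an unbounded quasi-homomorphism that stays bounded on the generating set. The second is that an automorphic orbit may contain arbitrarily long words and still be small from a suitable point of view: by Whitehead's lemma, all primitive elements omit one fixed subword.

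The theorem has since been extended one class at a time. Calegari \cite{Cal} treated surface groups. Brandenbursky and Marcinkowski \cite{BM} found quasi-homomorphisms of free and surface groups that are bounded on primitive elements and on simple loops, and Karlhofer \cite{Kar} studied free products. The widest result we know is due to Fournier-Facio and Wade \cite{FFW}. It covers non-elementary hyperbolic groups, finitely generated groups with infinitely many ends, and certain relatively hyperbolic groups and graph products. More generally, it covers every group $G$ with infinite $\Inn(G)$ for which $\Aut(G)$ is acylindrically hyperbolic. Further groups of this kind are given in \cite{EH,SV}.

These results leave open the natural general question: {\it is the automorphic width infinite for every finitely generated acylindrically hyperbolic group?} By \cite{FFW}, this would follow from an affirmative answer to the question of Genevois \cite[Question 1.1]{Gen} on whether $\Aut(G)$ is then acylindrically hyperbolic. The difficulty is that an automorphism need not respect a given action of $G$ on a hyperbolic space, even up to quasi-isometry.

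We answer the question on the width in the affirmative, with no assumption on torsion, on finite presentability or on the automorphism group. The proof does not pass through the question of Genevois, and the quasi-homomorphisms we obtain are not claimed to be invariant under automorphisms. As in \cite{BST}, it is enough that they be bounded on the generating set.

In Section 1 we find a substitute for Whitehead's lemma. Every finitely generated acylindrically hyperbolic group has a non-elementary acylindrical action on a hyperbolic space in which the translation length is bounded on each automorphic orbit (Theorem \ref{Tame}). The argument starts from the method of Bestvina and Paulin \cite{Bes,Pau}: if a given action does not have this property, the group splits. We then use the splitting to replace the action by a better one. The use of JSJ decompositions here follows the treatment of hyperbolic groups in \cite{Gen}.

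In Section 2 we deduce that the group has an infinite-dimensional space of homogeneous quasi-homomorphisms, each bounded on every automorphic orbit. It follows that $\wid(H,\Omega^*)=\infty$ whenever $\Omega$ is finite and $H$ is infinite (Theorem \ref{Width}).

Two questions seem to us to be the next ones to ask.
\medskip

\noindent{\bf Problem 1.} Let $G$ be a hyperbolic group and $g\in G$. Must the automorphic length of $g^n$ either stay bounded or grow linearly in $n$? For free and surface groups see \cite{BM}.
\medskip

\noindent{\bf Problem 2.} Do our results survive if automorphisms are replaced by surjective endomorphisms?

\section{Translation lengths in an automorphic orbit}

A {\it hyperbolic space} will be a connected graph that is hyperbolic in the sense of Gromov. An action of $G$ on such a space $X$ is {\it acylindrical} if for every $\eps$ there are $R$ and $N$ such that, for any two points at distance at least $R$, at most $N$ elements of $G$ move both points by at most $\eps$. The {\it translation length} of $g$ is $\tau(g)=\lim_n d(x,g^nx)/n$. An element is {\it loxodromic} if $\tau(g)>0$ and {\it elliptic} if its orbits are bounded. An acylindrical action is {\it non-elementary} if its orbits are unbounded and $G$ is not virtually cyclic. A group with such an action is {\it acylindrically hyperbolic} \cite{Osin}.

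We shall use the following facts about an acylindrical action of $G$.
\begin{itemize}
\item[(A1)] A subgroup either has bounded orbits, or is virtually cyclic and contains a loxodromic element, or contains independent loxodromic elements and hence a non-abelian free group \cite[Theorem 1.1]{Osin}. In particular, every element is elliptic or loxodromic.
\item[(A2)] If $g$ is loxodromic, then the commensurator $E(g)$ of $\langle g\rangle$ is virtually cyclic \cite[Lemma 6.5, Corollary 6.6]{DGO}. The orders of the finite subgroups of $E(g)$ have a bound that does not depend on $g$ \cite[Lemma 6.8]{Osin}.
\item[(A3)] Suppose that the action is non-elementary. If a subgroup $H$ has infinite intersection with each of its conjugates, then $H$ acts non-elementarily \cite[Lemma 7.1]{Osin}. In particular, the centre of $G$ is finite, and $G$ commensurates no infinite virtually cyclic subgroup.
\end{itemize}

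Fix a finite generating set $S$ of $G$ and write $|g|$ for the word length. We call an action of $G$ {\it tame} if there is a constant $c$ such that
$$
\tau(\f(g))\le c\,|g|\qquad\text{for all } g\in G,\ \f\in\Aut(G).
$$

\begin{Th}\label{Tame}
Every finitely generated acylindrically hyperbolic group admits a tame non-elementary acylindrical action on a hyperbolic space.
\end{Th}

\begin{proof}
Suppose first that $G$ has infinitely many ends or is word hyperbolic. Then $\Aut(G)$ is acylindrically hyperbolic, by \cite[Theorem 1.1]{GH} and \cite{Gen}. Take a non-elementary acylindrical action of $\Aut(G)$. By (A3), the map $G\to\Inn(G)$ has finite kernel and $\Inn(G)$ acts non-elementarily. This gives a non-elementary acylindrical action of $G$. The inner automorphisms given by $g$ and $\f(g)$ are conjugate in $\Aut(G)$, so $\tau(\f(g))=\tau(g)$ and the action is tame.

From now on $G$ is one-ended and is not word hyperbolic. By a {\it splitting} we mean a minimal action of $G$ on a simplicial tree, without inversions and without a fixed point, whose edge stabilizers are virtually cyclic. A splitting has finitely many orbits of edges, since $G$ is finitely generated. Its edge stabilizers are infinite, since $G$ is one-ended. A subgroup is {\it elliptic} in a tree if it fixes a vertex; this holds as soon as it holds for a subgroup of finite index.

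Given an action of $G$ on a hyperbolic space, we say that $g$ is {\it always elliptic} if $\f(g)$ is elliptic for every $\f\in\Aut(G)$.

\begin{Lem}\label{Split}
Suppose that an acylindrical action of $G$ on a hyperbolic space $X$ is not tame. Then $G$ has a splitting $T'$ such that

{\em (i)} every edge stabilizer of $T'$ contains an element that is not always elliptic on $X$;

{\em (ii)} every element that is always elliptic on $X$ fixes a vertex of $T'$.
\end{Lem}

\begin{proof}
Put $\lambda(\f)=\inf_{x\in X}\max_{s\in S}d(x,\f(s)x)$. Since $\tau(\f(g))\le\lambda(\f)|g|$, there are automorphisms $\f_n$ with $\lambda_n=\lambda(\f_n)\to\infty$. We write $g_n$ for $\f_n(g)$. Choose points $o_n$ moved by at most $\lambda_n+1$ by every $s_n$, $s\in S$, and fix a non-principal ultrafilter. The words ``almost all'' and the symbol $o(\lambda_n)$ refer to this ultrafilter.

The ultralimit of the pointed spaces $(X,d/\lambda_n,o_n)$ is an $\R$-tree, on which $G$ acts by $g(x_n)=(g_nx_n)$. By the definition of $\lambda_n$ there is no fixed point. Let $\cT$ be the minimal invariant subtree.

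We need two standard consequences of hyperbolicity. They hold for a constant $K$ that depends only on the hyperbolicity constant of $X$.
\begin{itemize}
\item[(H1)] If $d(x,h^2x)>d(x,hx)+K$ for some $x$, then the isometry $h$ is loxodromic.
\item[(H2)] Let $\gamma\colon[-L/2,L/2]\to X$ be a geodesic, and let $h$ move both of its endpoints by at most $\eps$. Then there is $t$ with $|t|\le\eps$ such that $d(h\gamma(s),\gamma(s+t))\le K$ whenever $|s|\le L/2-2\eps-K$.
\end{itemize}
Suppose that $g$ has no fixed point in $\cT$. Applying (H1) to points representing a point of its axis, we see that $g_n$ is loxodromic for almost all $n$. Thus
\begin{equation}\label{ell}
\text{every always elliptic element fixes a point of }\cT.
\end{equation}

The next claim is a version, for automorphisms, of the stability lemma of Groves and Hull \cite{GrH}. Arcs and tripods are non-degenerate, and their stabilizers are taken pointwise. An arc is {\it stable} if all its subarcs have the same stabilizer.

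\begin{Claim}\label{Stab}
There is a number $N$ for which the following hold in $\cT$.

{\em (a)} The stabilizer of an arc either has order at most $N$, or is infinite virtually cyclic and contains an element that is not always elliptic.

{\em (b)} The stabilizer of a tripod is finite.

{\em (c)} An arc with infinite stabilizer is stable.
\end{Claim}

\begin{proof}
Let $N$ be the acylindricity constant for $\eps=6K$.

(a) Let $A$ be the stabilizer of an arc $[p,q]$. Take geodesics $\gamma_n$, of length $L_n$, joining points $p_n$ and $q_n$ that represent $p$ and $q$. An element $g\in A$ moves $p_n$ and $q_n$ by $o(\lambda_n)$. By (H2) there are numbers $t_n(g)=o(\lambda_n)$ such that, for each fixed $\eta<1/2$ and almost all $n$,
\begin{equation}\label{shift}
d\bigl(g_n\gamma_n(s),\gamma_n(s+t_n(g))\bigr)\le K\qquad(|s|\le\eta L_n).
\end{equation}

Suppose that every $g\in A$ satisfies $|t_n(g)|\le5K$ for almost all $n$. Then any finitely many elements of $A$ move $\gamma_n(0)$ and $\gamma_n(L_n/4)$ by at most $6K$, for almost all $n$. As $\f_n$ is injective and $L_n\to\infty$, we get $|A|\le N$.

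Otherwise some $a\in A$ has $|t_n(a)|>5K$ for almost all $n$. For $x=\gamma_n(0)$, formula \eqref{shift} gives
$$
d(x,a_n^2x)-d(x,a_nx)\ge|t_n(a)|-3K>K,
$$
so $a_n$ is loxodromic. Also by \eqref{shift}, a commutator of two elements of $A$ moves $\gamma_n(0)$ and $\gamma_n(L_n/4)$ by at most $4K$, for almost all $n$. Hence there are at most $N$ such commutators. For $g\in A$, two of the elements $a^iga^{-i}g^{-1}$, $0\le i\le N$, therefore coincide, and $g$ commutes with a non-trivial power of $a$. Thus $A\le\f_n^{-1}(E(a_n))$, which is virtually cyclic by (A2).

(b) Represent the ends of the tripod by the vertices of a geodesic triangle in $X$, and its centre by a point $m_n$ close to all three sides. Represent the midpoints of the legs by points $x_n,y_n,z_n$, each close to the two corresponding sides. Here ``close'' and $O(1)$ refer to bounds that depend only on the hyperbolicity constant. For $g$ fixing the tripod, put
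$$
\sigma(x_n)=d(g_nx_n,m_n)-d(x_n,m_n),
$$
and define $\sigma(y_n)$ and $\sigma(z_n)$ in the same way. Apply \eqref{shift} to the side that passes near $x_n,m_n,y_n$, in this order. It gives $\sigma(x_n)=-t_n(g)+O(1)$ and $\sigma(y_n)=t_n(g)+O(1)$. So $\sigma(x_n)+\sigma(y_n)=O(1)$. The other two sides give the same bound for the other two pairs, whence $\sigma(x_n)=O(1)$ and $t_n(g)=O(1)$. Thus $g_n$ moves $x_n$ and $y_n$ by $O(1)$ for almost all $n$, and acylindricity bounds the number of such $g$.

(c) Let $J$ have infinite stabilizer, and take an element $a$ of infinite order in it. Let $g$ fix a subarc $J'$. The stabilizer of $J'$ is virtually cyclic by (a), so $g$ normalizes $\langle a^k\rangle$ for some $k\ge1$. Then $a^k$ fixes the subtree $J\cup gJ$, which is an arc by (b). Now $g$ maps $J$ isometrically into this arc and is the identity on $J'$. Hence $g$ fixes $J$.
\end{proof}

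By Claim \ref{Stab}, unstable arcs have finite stabilizers, and the stabilizers of a decreasing sequence of arcs are eventually constant. Under these conditions Guirardel's theorem \cite[Theorem 5.1]{Gui} gives two possibilities. The first is that $G$ splits over the stabilizer of a tripod or of an unstable arc. This is excluded because $G$ is one-ended. The second is that $\cT$ is a graph of actions in which each vertex tree $Y$, with stabilizer $G_Y$, has one of the following types.
\begin{itemize}
\item {\it Axial:} $Y$ is a line, and the image of $G_Y$ in its isometry group is finitely generated and has dense orbits.
\item {\it Seifert:} modulo its kernel, the action of $G_Y$ on $Y$ is dual to an arational measured foliation on a compact $2$-orbifold.
\item {\it Simplicial:} the action on $Y$ is simplicial.
\end{itemize}
Let $\Sigma$ be the skeleton of this decomposition. It is the bipartite simplicial tree whose vertices are the non-degenerate vertex trees and the points lying in at least two of them. It is minimal because $\cT$ is, so it has finitely many orbits of edges.

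The axial type does not occur. Indeed, $G_Y$ would be virtually polycyclic by Claim \ref{Stab}(a), and it would contain an element without fixed points in $\cT$. Some $\f_n(G_Y)$ would then contain a loxodromic element, so $G_Y$ would be virtually cyclic by (A1). Such a group has no dense orbit on a line.

If all vertex trees are simplicial, then so is $\cT$. After subdividing we take $T'=\cT$. Its edge stabilizers are infinite because $G$ is one-ended. So (i) follows from Claim \ref{Stab}(a), and (ii) from \eqref{ell}.

Finally, let some $Y$ be of Seifert type. It contains a tripod, so the kernel of the action of $G_Y$ is finite. An orbifold carrying an arational foliation contains an essential simple closed geodesic. Let $T_Y$ be the $G_Y$-tree dual to one such geodesic (see \cite[Section 5.1]{GL}). Its edge stabilizers are infinite virtually cyclic. By arationality, the infinite point stabilizers of $Y$ correspond to boundary components of the orbifold. Hence all point stabilizers of $Y$ are elliptic in $T_Y$, while an element of infinite order in an edge stabilizer of $T_Y$ fixes no point of $Y$, and so no point of $\cT$.

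We may therefore replace, equivariantly, the vertices of $\Sigma$ in the orbit of $Y$ by copies of $T_Y$. Collapse the old edges and let $T'$ be the minimal subtree. There is no fixed point, since $G_Y$ has none in $T_Y$. Property (i) follows from \eqref{ell}. For (ii), let $g$ fix a point $x\in\cT$. If $x$ is a vertex of $\Sigma$, then $g$ fixes this vertex, and it has not been replaced. If not, $x$ lies in a unique vertex tree $Y'$ and $g\in G_{Y'}$. Then either the vertex $Y'$ has not been replaced, or $g$ is elliptic in the tree that replaced it. In all cases $g$ is elliptic in $T'$, and (ii) follows from \eqref{ell}.
\end{proof}

The next lemma goes back to Rips and Sela \cite{RS}.

\begin{Lem}\label{Symm}
Let $T$ and $T'$ be splittings of $G$. If the edge stabilizers of $T$ are elliptic in $T'$, then the edge stabilizers of $T'$ are elliptic in $T$.
\end{Lem}

\begin{proof}
Replace each vertex $v$ of $T$ by a copy of $T'$, acted on by $G_v$. Attach each edge $e$ of $T$, equivariantly, at vertices fixed by $G_e$. All edge stabilizers of the resulting tree are elliptic in $T$. This tree maps equivariantly to $T'$: each copy maps identically, and each old edge maps to a geodesic segment.

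Let $\widehat T$ be its minimal subtree. It collapses onto $T$, so it has no fixed point, and its edge stabilizers are infinite because $G$ is one-ended. As $T'$ is minimal, every edge $e'$ of $T'$ lies in the image of some edge $\hat e$ of $\widehat T$. Then $G_{\hat e}$ is an infinite subgroup of the virtually cyclic group $G_{e'}$. It has finite index there and is elliptic in $T$, so $G_{e'}$ is elliptic in $T$.
\end{proof}

A splitting need not be acylindrical. We correct this with the tree of cylinders of Guirardel and Levitt \cite{GLcyl}. Call two edges of a splitting $T$ equivalent if their stabilizers are commensurable. The intersection of two such stabilizers is infinite and fixes the path between the edges, so each equivalence class is a subtree, called a {\it cylinder}. Two cylinders share at most one vertex. The stabilizer of the cylinder through $e$ is the commensurator of $G_e$.

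Let $T_c$ be the tree whose vertices are the vertices of $T$ and the cylinders, a vertex being joined to each cylinder that contains it. Clearly, a subgroup that is elliptic in $T$ is elliptic in $T_c$.

\begin{Lem}\label{Cyl}
Let $C$ bound the orders of the finite subgroups of the edge stabilizers of a splitting $T$. Then every arc of length $5$ in $T_c$ has stabilizer of order at most $C$. The action of $G$ on $T_c$ is acylindrical and non-elementary.
\end{Lem}

\begin{proof}
An arc of length $5$ contains a path $v,Y,v',Y',v''$, where $v,v',v''$ are vertices of $T$ and $Y\ne Y'$ are cylinders. Its stabilizer fixes an edge of $Y$ and an edge of $Y'$. It thus lies in two virtually cyclic edge stabilizers that are not commensurable, and so has order at most $C$.

Suppose that $g$ moves two distant vertices $x,y$ of $T_c$ by at most $\eps$. Then $g$ shifts the middle part of $[x,y]$ along $[x,y]$ by an integer $t$ with $|t|\le\eps$. Two elements with the same $t$ differ by an element fixing an arc of length $5$. So there are at most $(2\eps+1)C$ such elements, and the action is acylindrical.

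If the orbits were bounded, $G$ would fix a vertex of $T$ or preserve a cylinder. The first is false, and the second contradicts (A3).
\end{proof}

\begin{Lem}\label{Good}
Let $T$ be a splitting such that
\begin{equation}\label{star}
\f(G_e)\text{ is elliptic in }T\text{ for every edge }e\text{ and every }\f\in\Aut(G).
\end{equation}
Then the action of $G$ on $T_c$ is tame.
\end{Lem}

\begin{proof}
Suppose not, and let $T'$ be given by Lemma \ref{Split} with $X=T_c$. For $\f\in\Aut(G)$, let $T^\f$ be the tree $T$ with $g$ acting as $\f(g)$. It is a splitting with edge stabilizers $\f^{-1}(G_e)$. By \eqref{star}, their elements are always elliptic on $T_c$. By Lemma \ref{Split}(ii), these virtually cyclic groups are elliptic in $T'$.

By Lemma \ref{Symm}, the edge stabilizers of $T'$ are elliptic in $T^\f$, and this holds for every $\f$. Their elements are therefore always elliptic on $T_c$, contrary to Lemma \ref{Split}(i).
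\end{proof}

We can now finish the proof of the theorem. Take any non-elementary acylindrical action of $G$ on a hyperbolic space $X$. We may assume that it is not tame. By Lemmas \ref{Cyl} and \ref{Good}, it suffices to find a splitting that satisfies \eqref{star}.

Let $\cA$ be the class of virtually cyclic subgroups of $G$, finite ones included. Let $\cH$ be the class of cyclic subgroups generated by elements that are always elliptic on $X$. An {\it $(\cA,\cH)$-tree} is a point or a splitting in which every member of $\cH$ is elliptic. Both classes are invariant under $\Aut(G)$, so $T^\f$ is an $(\cA,\cH)$-tree whenever $T$ is. By Lemma \ref{Split}, there is an $(\cA,\cH)$-tree $T'$ that is not a point.

1) Suppose that some edge stabilizer $G_e$ of some $(\cA,\cH)$-tree contains an always elliptic element $g$ of infinite order. Collapse all edges outside the orbit of $e$, and call the resulting $(\cA,\cH)$-tree $T$. For each $\f$, the group $\langle\f(g)\rangle$ belongs to $\cH$ and has finite index in $\f(G_e)$. So $T$ satisfies \eqref{star}.

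2) Suppose now that there is no such edge stabilizer. Let $T$ be an $(\cA,\cH)$-tree and $e$ an edge of it. Then $G_e$ contains an element $g$ such that $\f(g)$ is loxodromic on $X$ for some $\f$. The stabilizer of the cylinder through $e$ is $\f^{-1}(E(\f(g)))$. By (A2) it is virtually cyclic, so it contains $G_e$ with finite index and is elliptic in $T$. Again by (A2), the orders of its finite subgroups are at most a constant $C$ that depends only on the action on $X$.

It follows that the minimal subtree of $T_c$ is an $(\cA,\cH)$-tree with the same elliptic subgroups as $T$. By Lemma \ref{Cyl}, its arcs of length $5$ have stabilizers of order at most $C$. We can thus apply the following case of a theorem of Guirardel and Levitt \cite[Theorem 8.2]{GL} (see also Theorem 8.7 there).

\begin{Th}[Guirardel--Levitt]\label{JSJ}
Let $G$ be a finitely generated group, $\cA$ the class of its virtually cyclic subgroups, and $\cH$ a class of subgroups. Suppose there are $k$ and $C$ such that every $(\cA,\cH)$-tree has the same elliptic subgroups as some $(\cA,\cH)$-tree in which arcs of length greater than $k$ have stabilizers of order at most $C$. Then there is an $(\cA,\cH)$-tree $T_J$, a JSJ tree, whose edge stabilizers are elliptic in all $(\cA,\cH)$-trees, and each of whose vertex stabilizers has one of the following properties:

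{\em (i)} it is elliptic in every $(\cA,\cH)$-tree;

{\em (ii)} it acts irreducibly on no $(\cA,\cH)$-tree;

{\em (iii)} it has a finite normal subgroup with quotient the fundamental group of a compact hyperbolic $2$-orbifold.
\end{Th}

Suppose that $T_J$ is a point, so that $G$ is its vertex stabilizer. By Lemma \ref{Cyl} and (A1), $G$ acts irreducibly on the minimal subtree of $T'_c$, which is an $(\cA,\cH)$-tree. This excludes (i) and (ii). Property (iii) would make $G$ word hyperbolic, contrary to our assumption.

So $T_J$ is a splitting. Its edge stabilizers are elliptic in $T_J^\f$ for every $\f$, which is condition \eqref{star}. Theorem \ref{Tame} is proved.
\end{proof}

\begin{Rem}
Suppose that $G$ does not split over any finite or virtually cyclic subgroup, for instance because it has property (T). The proof of Lemma \ref{Split} then shows that {\it every} acylindrical action of $G$ is tame, however large its outer automorphism group may be.
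\end{Rem}

\section{The automorphic width}

A function $\Delta\colon G\to\R$ is a {\it quasi-homomorphism} if its {\it defect}
$$
D(\Delta)=\sup_{g,h\in G}|\Delta(gh)-\Delta(g)-\Delta(h)|
$$
is finite. It is {\it homogeneous} if $\Delta(g^n)=n\Delta(g)$ for all $g\in G$ and $n\in\Z$. Every quasi-homomorphism $\Delta$ lies at bounded distance from the homogeneous one given by $\overline\Delta(g)=\lim_n\Delta(g^n)/n$.

\begin{Th}\label{Width}
Let $G$ be a finitely generated acylindrically hyperbolic group.

{\em (i)} There is an infinite-dimensional space of homogeneous quasi-homomorphisms of $G$, each of which is bounded on every orbit of $\Aut(G)$.

{\em (ii)} Let $\Omega\subseteq G$ be finite, and suppose that the subgroup $H$ generated by $\Omega^*$ is infinite. Then $\wid(H,\Omega^*)=\infty$. Moreover, the Cayley graph of $H$ with respect to $\Omega^*$ contains a quasi-isometrically embedded copy of $\Z^m$ for every $m$.

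In particular, the automorphic width of $G$ is infinite.
\end{Th}

\begin{proof}
Let $G$ act on $X$ as in Theorem \ref{Tame}, and let $H$ be any infinite normal subgroup of $G$. By (A3), the action of $H$ is non-elementary and acylindrical. The quasi-homomorphisms we need are the counting functions of Fujiwara \cite{Fuj} and of Bestvina and Fujiwara \cite{BF}.

\begin{Lem}\label{QH}
There is an infinite-dimensional space of homogeneous quasi-homomorphisms $\Delta$ of $H$, each satisfying $|\Delta(h)|\le c_\Delta\tau(h)$ for some constant $c_\Delta$ and all $h\in H$.
\end{Lem}

\begin{proof}
Let $w$ be an oriented edge path in $X$, and let $0<W<|w|$ be an integer. For a path $\alpha$, let $|\alpha|_w$ be the largest number of non-overlapping $H$-translates of $w$ in $\alpha$. For vertices $x,y$ put
$$
c_w(x,y)=d(x,y)-\inf_\alpha\bigl(|\alpha|-W|\alpha|_w\bigr),
$$
where $\alpha$ runs over the paths from $x$ to $y$. Fix a vertex $o$ and set
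$$
\Delta_w(h)=c_w(o,ho)-c_{w^{-1}}(o,ho).
$$
These functions are quasi-homomorphisms \cite{Fuj}. A non-elementary acylindrical action satisfies the condition WPD of \cite{BF}. For such actions it is shown in \cite{BF} (Theorem 1, its proof, and Proposition 6) that a suitable sequence of the $\Delta_w$ is linearly independent modulo bounded functions. The corresponding $\overline\Delta_w$ are then linearly independent.

Since $|\alpha|\ge W|\alpha|_w$, we have $0\le c_w(x,y)\le d(x,y)$. Hence $|\Delta_w(h)|\le d(o,ho)$ and $|\overline\Delta_w(h)|\le\tau(h)$. We take the span of the $\overline\Delta_w$.
\end{proof}

The action is tame, so every $\Delta$ in this space satisfies
\begin{equation}\label{bound}
|\Delta(\f(g))|\le c_\Delta\,c\,|g|
\end{equation}
whenever $\f\in\Aut(G)$ and $\f(g)\in H$. For $H=G$ this is (i).

Now let $H$ be as in (ii); it is characteristic in $G$. By \eqref{bound}, $|\Delta|$ is bounded on $\Omega^*$ by some $M>0$. If $h$ is a product of $k$ elements of $\Omega^*$, then $|\Delta(h)|\le kM+kD(\Delta)$. Therefore
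\begin{equation}\label{lower}
l_\Omega(h)\ge\frac{|\Delta(h)|}{M+D(\Delta)}\qquad(h\in H).
\end{equation}
Choose $\Delta$ and $h$ with $\Delta(h)\ne0$. Then $l_\Omega(h^n)$ grows linearly in $n$, and the width is infinite.

The last assertion follows by the usual argument for bi-invariant metrics. Take linearly independent $\Delta_1,\ldots,\Delta_m$ from Lemma \ref{QH}, and elements $h_1,\ldots,h_m\in H$ for which the matrix $(\Delta_i(h_j))$ is invertible. For $\mathbf k\in\Z^m$ put
$$
f(\mathbf k)=h_1^{k_1}\cdots h_m^{k_m}.
$$
The set $\Omega^*$ is closed under conjugation, so the metric $l_\Omega(x^{-1}y)$ is bi-invariant. Changing $k_j$ by one therefore moves $f(\mathbf k)$ by at most $l_\Omega(h_j)$, and $f$ is Lipschitz. On the other hand,
$$
\Bigl|\Delta_i\bigl(f(\mathbf k)^{-1}f(\mathbf k')\bigr)-\sum_j(k_j'-k_j)\Delta_i(h_j)\Bigr|\le2mD(\Delta_i).
$$
Together with \eqref{lower} and the invertibility of the matrix, this bounds the distance from $f(\mathbf k)$ to $f(\mathbf k')$ below by a positive multiple of $\|\mathbf k-\mathbf k'\|$, minus a constant.
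\end{proof}

The theorem applies to groups whose automorphisms have not been described.

\begin{Cor}
The following groups have infinite automorphic width:

{\em (i)} every finitely generated subgroup of a word hyperbolic group that is not virtually cyclic;

{\em (ii)} every group given by a $C'(1/6)$ presentation with finitely many generators and infinitely many relators.
\end{Cor}

\begin{proof}
A group as in (i) acts properly, with unbounded orbits, on a Cayley graph of the ambient group. This action is acylindrical and non-elementary. The groups in (ii) are acylindrically hyperbolic by the theorem of Gruber and Sisto \cite{GS}.
\end{proof}

\begin{Rem}
(i) Finite generation cannot be omitted from either theorem. A free group of infinite rank is acylindrically hyperbolic, its primitive elements form one automorphic orbit, and its width relative to that orbit is two \cite{BST}.

(ii) Let $G$ be a finitely generated acylindrically hyperbolic normal subgroup of an arbitrary group $\Gamma$. Conjugation by $\Gamma$ induces automorphisms of $G$. By Theorem \ref{Width}, $G$ is not a product of finitely many conjugacy classes of $\Gamma$ contained in $G$. No hyperbolicity of $\Gamma$ is needed.
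\end{Rem}

\end{document}
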